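\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\D{\mathrm{D}}
\def\dif{\,\mathrm{d}}
\def\dia{\diamond}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}

\title{\textsc{Regularisation by log-concave noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
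\noindent We prove strong existence and path-by-path uniqueness for
\[
\mathrm{d}Y_t=b(t,Y_t)\dif t+\mathrm{d}X_t,\qquad b\in L^q_tC^\alpha_x,\quad q\in(1,2],\quad \alpha>1-\frac1{q'H},
\]
for every process $X$ with log-concave marginals whose covariance is comparable to that of fractional Brownian motion of index $H\in(0,1)$. This is the whole subcritical range, and it coincides with the range known for Gaussian noise. No independence, Markov property or local nondeterminism is assumed: the class contains processes whose future is known in advance up to a Lipschitz path. The proof combines an induction on scales with a dimension-free substitute for the Cameron--Martin theorem, valid for all log-concave measures, which we derive from optimal transport and the Kannan--Lov\'asz--Simonovits inequality. We also construct Wick integrals of anticipating integrands against these processes.
\end{abstract}

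\section*{Introduction}

In \cite{CM} Cameron and Martin showed that Wiener measure may be translated by a sufficiently regular path $h$, at the price of a density which would now be called a Wick exponential:
\[
\E F(W+h)=\E\Big[F(W)\exp_\dia\Big(\int_0^1\dot h_t\dif W_t\Big)\Big].
\]
Two parts of Gaussian stochastic calculus descend from this identity. Differentiating it in $h$ produces Wick products and centred stochastic integrals. Its other consequence is that averaging over the noise smooths arbitrary functions. This is why adding noise to an ill-posed differential equation can make it well posed, as discovered by Zvonkin and Veretennikov \cite{Zvo,Ver}. Davie \cite{Dav} proved that uniqueness even holds for almost every fixed Brownian path. For fractional Brownian motion (fBm) the theory was developed in \cite{NO,CG}, and carried to the limit allowed by scaling in \cite{GG}.

Bellingeri and Ferrucci \cite{BF} have recently shown that the first part needs no Gaussian structure. They define a Wick integral directly from the law of a process $X$, without representing $X$ in terms of an underlying noise. Their integrands are entire functions of $X_t$, and they name as open directions the treatment of anticipating integrands, of rough paths, and of less regular functions. The last of these raises a broader question. Is there a large class of non-Gaussian processes, described only through their law, for which the smoothing effect survives at full strength?

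Our purpose is to show that log-concave processes form such a class, and that for them the covariance is the only quantity to be checked. In Section~\ref{sec:proc} we introduce these processes and show by example that quasi-invariance and local nondeterminism both fail for them. We also construct their Wick integrals, for anticipating integrands and, in the case of one-forms, for $H>\frac14$; this follows quickly from the Kannan--Lov\'asz--Simonovits (KLS) inequality. In Section~\ref{sec:CM} we prove our main tool, Theorem~\ref{thm:CM}. For an isotropic log-concave measure $\mu$ in any dimension and a small random vector $\xi$ of our choice, it reads
\[
\mu(S)\le 2\sup_y\PP\big[\,y+\xi\in S+\cE\,\big].
\]
Here the errors in $\cE$ are comparable in size to $\xi$, but almost orthogonal to a subspace that we may prescribe. The inequality lets us bound the probability of an event as if the process contained a small independent summand. In Section~\ref{sec:avg} we apply it repeatedly, gaining a small power of the frequency each time, and obtain Gaussian-order cancellation in oscillatory integrals along solutions of equations driven by $X$. In Section~\ref{sec:sde} we deduce our main result, Theorem~\ref{thm:main}: almost surely, for every $y$, the equation
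\begin{equation}\label{eq:sde}
Y_t=y+\underbrace{\int_0^tb(r,Y_r)\dif r}_{b\,\in\, L^q_tC^\alpha_x,\ \ \alpha\,>\,1-\frac1{q'H}}+\underbrace{\vphantom{\int_0^t}X_t}_{\text{log-concave, covariance of order that of fBm}}
\end{equation}
has exactly one solution. Here $q\in(1,2]$ and $q'$ is the conjugate exponent. For autonomous drifts the condition is $\alpha>1-\frac1{2H}$, so that $b$ may be a distribution when $H<\frac12$.

\subsection*{Comparison with earlier work, and outlook}

For fBm our main theorem is due to Galeati and Gerencs\'er \cite{GG}, and in the autonomous case to Catellier and Gubinelli \cite{CG}. We take from these papers the exponents, and the principle that uniqueness follows from a Young estimate on $\int\nabla b(Y)\dif t$ along one solution. Their probabilistic input is Girsanov's theorem or the stochastic sewing lemma \cite{Le}, which is applied through the smoothness of the law of $X_t$ given the past. Non-Gaussian noises have been treated when they are built from independent increments, as in \cite{HL}, or under small ball hypotheses \cite{RT}. We know of no earlier result that reaches the Gaussian threshold from a shape constraint on the law and a bound on the covariance. Example~\ref{ex:predict} shows that in our class conditioning on the past can remove nearly all the randomness.

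The work closest to Section~\ref{sec:CM} is that of Ambrosio, Gennaioli, Savar\'e and Shaposhnikov \cite{AGSS}. They prove closability of the gradient and a Rademacher theorem for log-concave measures, by transporting the measure towards small balls and using McCann's bounds on interpolated densities \cite{McC}. We use a transport of the same kind. What we need in addition is an estimate that prescribes the displacement, is uniform in the dimension, and remains useful for very rare events. Uniformity comes from the KLS inequality, proved this year in \cite{BKL,BK} following work of Song and Zhang, which we use as a black box. Iterating a Poincar\'e inequality along an Appell sequence, as we do in Section~\ref{sec:proc}, is the easy converse of the criterion behind those proofs. Induction on scales is borrowed from harmonic analysis, see e.g.\ \cite{BG}.

Several questions remain. We do not reach Davie's endpoint of bounded measurable drifts at $H=\frac12$, nor the moment bounds on the flow obtained in \cite{GG}. Our Wick integrals, unlike the time integrals in \eqref{eq:sde}, still require analytic integrands. It would also be natural to consider multiplicative noise and equations driven by log-concave fields, since Theorem~\ref{thm:CM} makes no reference to a time variable.

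\section{Log-concave processes and their Wick integrals}\label{sec:proc}

Fix $d\ge1$, $H\in(0,1)$ and $\Lambda\ge1$. Set $\eta\coloneqq\min(H,\frac12)$ and let $B$ be a $d$-dimensional fBm of index $H$. We write $X_{s,t}=X_t-X_s$, and $\lesssim$ for an inequality up to a constant depending only on the parameters that have been fixed. We consider processes $X\colon[0,1]\times\Omega\to\R^d$ subject to the following

\begin{conditions}\label{cond}\leavevmode
\begin{enumerate}
\item $X$ is continuous and centred, and $X_0=0$;
\item for all $0<t_1<\dots<t_m\le1$ the vector $(X_{t_1},\dots,X_{t_m})$ has a log-concave density;
\item for every finite linear combination $\phi(x)=\sum_ia_i\cdot x_{t_i}$,
\[
\Lambda^{-1}\,\E\phi(B)^2\le\E\phi(X)^2\le\Lambda\,\E\phi(B)^2.
\]
\end{enumerate}
\end{conditions}

Linear maps preserve log-concavity, and $B$ is self-similar with stationary increments. Hence for every $[s,s+\ell]\subset[0,1]$ the process
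\begin{equation}\label{eq:rescale}
\widetilde X_t\coloneqq\ell^{-H}X_{s,s+\ell t}
\end{equation}
satisfies Conditions~\ref{cond} with the same $\Lambda$. By Borell's lemma $\|X_{s,t}\|_{L^p}\lesssim p|t-s|^H$. By Kolmogorov's criterion, $X$ is therefore $\gamma$-H\"older for all $\gamma<H$, and each moment of $\|X\|_\infty$ is bounded uniformly over the class. The covariance matrix of the increments of a component of $B$ on the grid of mesh $1/n$ has entries $O(n^{-2H}(1+|k-l|)^{2H-2})$, and is diagonal if $H=\frac12$. Summing along a row gives
\begin{equation}\label{eq:incr}
\E\Big(\sum_{k=1}^na_k\cdot X_{\frac{k-1}n,\frac kn}\Big)^2\lesssim n^{-2\eta}\sum_{k=1}^n|a_k|^2 .
\end{equation}

A probability measure on a Euclidean space is \emph{isotropic} if it is centred and has identity covariance. We recall the KLS inequality.

\begin{theorem}[{\cite[Theorem 1.1]{BKL}, \cite{BK}}]\label{thm:KLS}
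There is a universal constant $L\ge1$ such that $\operatorname{Var}_\mu F\le L^2\int|\nabla F|^2\dif\mu$ for every isotropic log-concave measure $\mu$, in any dimension, and every locally Lipschitz $F\in L^2(\mu)$.
\end{theorem}

\begin{example}[Random series]
Let $(h_j)$ be an orthonormal basis of the Cameron--Martin space of $B$, and let $(\xi_j)$ be any sequence with isotropic log-concave marginals. For instance, it may consist of independent blocks of any sizes, each uniform on an isotropic convex body. The continuous version of $X_t=\sum_j\xi_jh_j(t)$ satisfies Conditions~\ref{cond} with $\Lambda=1$. The Cameron--Martin theorem fails already when the $\xi_j$ are independent and uniform: by Kakutani's theorem, translation by $\sum_ja_jh_j$ gives a singular law whenever $\sum_j|a_j|=\infty$.
\end{example}

\begin{example}[Lack of local nondeterminism]\label{ex:predict}
Take $d=1$, $H=\frac12$ and $\eps>0$. Let $(\varphi_k)$ be an orthonormal basis of $L^2[\frac12,1]$ made of bounded functions, and choose integers $N_k\ge2$ with $\sum_k\|\varphi_k\|_\infty N_k^{-1/2}\le\eps$. Label an orthonormal basis of $L^2[0,\frac12]$ as $(\psi_{k,i})_{k\ge1,\,1\le i<N_k}$. Let $E_k$ be independent vectors, each made of $N_k$ independent standard exponential variables. Let $\xi_k,\xi_{k,1},\dots,\xi_{k,N_k-1}$ be the coordinates of $E_k-\E E_k$ in an orthonormal basis whose first vector is $N_k^{-1/2}(1,\dots,1)$. Then
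\[
X_t=\sum_k\xi_k\int_0^t\varphi_k+\sum_{k,i}\xi_{k,i}\int_0^t\psi_{k,i}
\]
satisfies Conditions~\ref{cond} and has exactly the Brownian covariance. Its restriction to $[0,\frac12]$ determines the $\xi_{k,i}$, hence the differences between the entries of $E_k$, hence $\xi_k-\sqrt{N_k}\min E_k$. Since $\min E_k$ is exponential with mean $1/N_k$, the process $X$ is the sum of a path known at time $\frac12$ and a path whose Lipschitz constant has $L^2$ norm at most $\sqrt2\eps$. In particular
\[
\E\operatorname{Var}(X_t\mid X_r,\ r\le s)\le2\eps^2(t-s)^2,\qquad\tfrac12\le s<t\le1 .
\]
\end{example}

We now turn to Wick integrals. Let $\cH\subset L^2(\Omega)$ be the closed span of the variables $X^i_t$. For a polynomial $F=p(h_1,\dots,h_m)$ in finitely many of them, let $\D F=\sum_i\partial_ip(h_1,\dots,h_m)\otimes h_i\in L^2(\Omega;\cH)$. Let $\dia$ be the Wick product associated to the law of $X$, under which its Appell polynomials multiply like monomials \cite[\S1]{BF}. Both operations are well defined because the marginals have densities. For a centred linear $h$, the defining properties of Appell polynomials give
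\begin{equation}\label{eq:wick}
\E[F\dia h]=0,\qquad\D(F\dia h)=F\otimes h+(\D F)\dia h .
\end{equation}
Let $\mathbb D$ be the completion of the polynomials under the norm $\|F\|_{\mathbb D}^2=\sum_{k\ge0}(2L)^{2k}\|\D^kF\|^2_{L^2(\Omega;\cH^{\otimes k})}$.

\begin{proposition}[Wick integral]
For finitely many polynomials $F_i$ and centred linear $h_i$,
\begin{equation}\label{eq:meyer}
\Big\|\sum_iF_i\dia h_i\Big\|_{L^2}\le\sum_{k\ge0}L^{k+1}\Big\|\sum_i\D^kF_i\otimes h_i\Big\|_{L^2}.
\end{equation}
In particular $F\mapsto F\dia h$ extends continuously to $\mathbb D$. If $u\colon[0,1]\to\mathbb D$ is $\gamma$-H\"older with $\gamma>\frac12-\eta$, then
\[
\int_0^1u_t\dia\mathrm dX^j_t\coloneqq\lim_{n=2^m\to\infty}\ \sum_{k=0}^{n-1}u_{\frac kn}\dia X^j_{\frac kn,\frac{k+1}n}
\]
exists in $L^2$ and is centred.
\end{proposition}

\begin{proof}
Put $W_k=\sum_i(\D^kF_i)\dia h_i$ and $U_k=\sum_i\D^kF_i\otimes h_i$. By \eqref{eq:wick}, $W_k$ is centred and $\D W_k=U_k+W_{k+1}$. Theorem~\ref{thm:KLS}, applied to each component in orthonormal coordinates, gives $\|W_k\|\le L\|U_k\|+L\|W_{k+1}\|$. Since $W_k=0$ for large $k$, \eqref{eq:meyer} follows. If the $h_i$ are distinct increments of $X^j$ on the grid of mesh $1/n$, then by \eqref{eq:incr} and Cauchy--Schwarz its right hand side is $\lesssim n^{-\eta}(\sum_i\|F_i\|_{\mathbb D}^2)^{1/2}$. The difference of two consecutive Riemann sums has this form with $\|F_i\|_{\mathbb D}\lesssim n^{-\gamma}$. Its norm is thus $\lesssim n^{1/2-\eta-\gamma}$, which is summable over $n=2^m$.
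\end{proof}

\begin{remark}
No adaptedness is required of $u$. By the moment bound above, a monomial of degree $m$ in $X_t$ is an $H$-H\"older path in $\mathbb D$ of norm at most $C^mm!$. The integrands $f(X_t)$ of \cite{BF}, with $f$ entire of small enough exponential type, are therefore covered for all $H>\frac14$.
\end{remark}

We close the section with the geometric information needed later. For a continuous path $w$ on an interval $J$ put
\[
\|w\|_{V(J)}\coloneqq\sup_J|w|+\|w\|_{2\text{-var},J},
\]
and omit $J$ when it is $[0,1]$. For $N$ a power of $2$, let $\cP_N$ be the space of polygonal paths that start at $0$ and have nodes on the grid of mesh $1/N$. We give it the Euclidean norm $|h|=\sup\{\phi(h):\E\phi(X)^2\le1\}$, where $\phi$ ranges over linear combinations of values on this grid. The polygonal interpolation $X^N$ of $X$ is then isotropic and log-concave in $\cP_N$.

\begin{lemma}\label{lem:grid}
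Let $K,n\le N$ be powers of $2$. The following bounds hold uniformly in $K,n,N$.
\begin{enumerate}
\item If $\Delta_k(t)=(1-|Kt-k|)_+$ with $1\le k\le K$, and $v\in\R^d$ is a unit vector, then $|\Delta_kv|\lesssim K^H$.
\item If $h\in\cP_N$ then $\|h\|_V\lesssim|h|$. If moreover $h$ vanishes on the grid of mesh $1/n$, then $\|h\|_V\lesssim n^{-\eta}|h|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\phi(x)=\sum_ja_j\cdot x_{t_j}$ put $\Phi(\omega)=\sum_ja_j(e^{i\omega t_j}-1)$. The spectral representation of fBm gives $\E\phi(B)^2=c_H\int|\Phi|^2|\omega|^{-1-2H}\dif\omega$. Since $\Delta_k(0)=0$, Fourier inversion gives $\phi(\Delta_kv)=\frac1{2\pi}\int\widehat\Delta_k\,\Phi\cdot v\dif\omega$. By Cauchy--Schwarz, $|\Delta_kv|^2\lesssim\int|\widehat\Delta_k|^2|\omega|^{1+2H}\dif\omega\lesssim K^{2H}$. The integral converges because $\widehat\Delta_k=O(\omega^{-2})$ and $H<1$.

Let $h^m$ be the interpolation of $h$ on the grid of mesh $1/m$, with $m<N$ a power of $2$. Then $h^{2m}-h^m$ is a sum of non-overlapping tents, whose heights $c_k$ are half-differences of consecutive increments of $h$. By duality from \eqref{eq:incr}, $\sum_k|c_k|^2\lesssim m^{-2\eta}|h|^2$. Inserting the endpoints of the tents in a partition changes a sum of squared increments downwards by at most a factor $2$, so $\|h^{2m}-h^m\|_V^2\lesssim\sum_k|c_k|^2$. Summing over $m=n,2n,\dots$ gives $\|h-h^n\|_V\lesssim n^{-\eta}|h|$. Both claims follow, since $\|h^1\|_V\lesssim|h|$.
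\end{proof}

\section{A substitute for the Cameron--Martin theorem}\label{sec:CM}

In this section $\mu$ is an isotropic log-concave measure on a Euclidean space of arbitrary finite dimension, $P$ is an orthogonal projection of rank $n\ge1$, and $\delta\in(0,1]$. All constants are universal.

\begin{theorem}[Approximate translations]\label{thm:CM}
There are constants $c,C>0$ with the following property. Let $u_1,\dots,u_k$ be vectors with
\[
\sum_i|u_i|\le\sigma\le c\,\delta n^{-2},
\]
let $\zeta$ be any random vector in $[0,1]^k$, and put
\[
\xi(\zeta)=\sum_i\zeta_iu_i,\qquad\cE=\{e:|e|\le C\sigma,\ |Pe|\le C\delta\sigma\}.
\]
Then for every open set $S$,
\[
\mu(S)\le2\sup_y\PP\big[\,y+\xi(\zeta)\in S+\cE\,\big].
\]
\end{theorem}

\begin{remark}
The set $\cE$ cannot be omitted. For $N$ independent exponential variables, the set $S=\{0<\min_ix_i<2/N\}$ has measure $1-e^{-2}$, yet it meets each line of direction $(1,\dots,1)$ in a segment of length $2/\sqrt N$.
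\end{remark}

We shall construct deformations $S_\zeta$ of $S$, each of measure at least $\mu(S)/2$, which differ from one another by approximate translations, and then count their overlaps. The first ingredient is a form of McCann's displacement convexity, along the generalised geodesics of \cite[\S9.2]{AGS}.

\begin{lemma}\label{lem:mccann}
Let $\nu$ be an absolutely continuous probability measure. Let $T_i$ be finitely many gradients of convex functions, defined $\nu$-a.e., with $(T_i)_\#\nu\le c_i\mu$. If $t_i\ge0$ and $\sum_it_i=1$, then $T=\sum_it_iT_i$ satisfies $T_\#\nu\le\big(\prod_ic_i^{t_i}\big)\mu$.
\end{lemma}

\begin{proof}
We use two facts from \cite[\S4]{McC}, in which derivatives are taken in the sense of Alexandrov. A gradient of a convex function that maps one density to another satisfies the Jacobian equation almost everywhere for the first density. Also, any gradient $T$ of a convex function maps $\det\nabla T(z)\dif z$ to a measure dominated by Lebesgue measure. Let $p_\nu,p_\mu$ be the densities. The first fact gives $p_\nu\le c_i\,p_\mu(T_i)\det\nabla T_i$, $\nu$-a.e. Both $p_\mu$ and the determinant on positive semidefinite matrices are log-concave, so taking geometric means gives $p_\nu\le(\prod_ic_i^{t_i})\,p_\mu(T)\det\nabla T$. We conclude by the second fact.
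\end{proof}

The second ingredient is a set on which a monotone map acts almost as a translation, as far as $P$ can see. The displacement must be bounded independently of the dimension, and this is where Theorem~\ref{thm:KLS} is used.

\begin{lemma}\label{lem:block}
Let $R=64L^2$ and let $\omega$ be a unit vector in the range of $P$. There exist a gradient $U$ of a convex function with $U_\#\mu\le2\mu$, a vector $v$ in the range of $P$ with $v\cdot\omega\ge\frac18$, and a Borel set $Q$ with $\log(2/\mu(Q))\lesssim n^2/\delta$, such that for all $z,z'\in Q$
\[
|Pz-Pz'|\le\delta,\qquad|U(z)-z|\le R,\qquad|P(U(z)-z)-v|\le\delta .
\]
\end{lemma}

\begin{proof}
Let $m$ be the median of $z\cdot\omega$ and let $\mu_+=2\cdot1_{\{z\cdot\omega\ge m\}}\,\mu$. Let $U$ be the Brenier map from $\mu$ to $\mu_+$, and put $D(z)=U(z)-z$. Peyre's inequality \cite{Pey} states that
\[
W_2(\mu,\mu_+)\le2\sup\Big\{\int F\dif(\mu_+-\mu):\int|\nabla F|^2\dif\mu\le1\Big\}.
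\]
Since $|\mathrm d\mu_+/\mathrm d\mu-1|=1$, the supremum is at most $L$ by Theorem~\ref{thm:KLS}. Thus $\int|D|^2\dif\mu\le4L^2$, and $\int_{|D|>R}|D|\dif\mu\le\frac1{16}$. An isotropic log-concave density on the line is bounded by $1$, so
\[
\int D\cdot\omega\dif\mu=\int|z\cdot\omega-m|\dif\mu(z)\ge\tfrac14 .
\]
These two bounds give $\mu\{D\cdot\omega\ge\frac18,\ |D|\le R\}\ge\frac1{16R}$. As $\int|Pz|^2\dif\mu=n$, the part of this set on which $|Pz|^2\le32Rn$ has measure at least $\frac1{32R}$. It can be split into at most $(Cn/\delta)^{2n}$ pieces, on each of which $Pz$ and $PD(z)$ range over sets of diameter at most $\delta$. Let $Q$ be a piece of largest measure and let $v=PD(z_0)$ for some $z_0\in Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
As $\omega$ varies, the convex hull of the vectors $v$ of Lemma~\ref{lem:block} contains the ball of radius $\frac19$ in the range of $P$. Otherwise a separating direction $\omega$ would contradict $v\cdot\omega\ge\frac18$. We can therefore find triples $(U_r,v_r,Q_r)$ as in the lemma, weights $\tau_r\ge0$ and labels $i(r)$, for $r=1,\dots,m$, such that
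\begin{equation}\label{eq:hull}
\sum_{r:\,i(r)=i}\tau_rv_r=-Pu_i\quad(1\le i\le k),\qquad\sum_r\tau_r\le9\sigma\le\tfrac12 .
\end{equation}

\emph{The deformations.} Let $\nu_r=\mu(\,\cdot\mid Q_r)$, and let $T_r$ be the Brenier map from $\nu_r$ to $\mu$. After removing a null set from $Q_r$, the map $T_r$ is defined, Borel and monotone on $Q_r$. Put $D_r(z)=U_r(z)-z$ and, for $\zeta\in[0,1]^k$,
\[
\Phi_{r,\zeta}(z)=(1-\tau_r)T_r(z)+\tau_r\big(z+\zeta_{i(r)}D_r(z)\big),\qquad z\in Q_r .
\]
This is a convex combination of $T_r$, the identity and $U_r$. The first maps $\nu_r$ to $\mu$, and the other two map it to measures bounded by $2\mu/\mu(Q_r)$. By Lemma~\ref{lem:mccann}, $(\Phi_{r,\zeta})_\#\nu_r\le(2/\mu(Q_r))^{\tau_r}\mu$. Define
\[
S^0_\zeta=S,\qquad S^r_\zeta=\Phi_{r,\zeta}\big(T_r^{-1}S^{r-1}_\zeta\big),\qquad S_\zeta=S^m_\zeta .
\]
The sets $\{(\zeta,x):x\in S^r_\zeta\}$ are analytic, hence universally measurable. We have
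\[
\mu(S^{r-1}_\zeta)=\nu_r(T_r^{-1}S^{r-1}_\zeta)\le\nu_r(\Phi_{r,\zeta}^{-1}S^r_\zeta)\le(2/\mu(Q_r))^{\tau_r}\mu(S^r_\zeta).
\]
Since $\sum_r\tau_r\log(2/\mu(Q_r))\lesssim\sigma n^2/\delta\le c$, we obtain $\mu(S)\le2\mu(S_\zeta)$ for all $\zeta$ if $c$ is small enough. Averaging over $\zeta$ and using Fubini's theorem,
\begin{equation}\label{eq:packing}
\mu(S)\le2\sup_x\PP[x\in S_\zeta].
\end{equation}

\emph{The overlaps.} Suppose that $x\in S_\zeta\cap S_{\zeta'}$. Then there are points $x_0\in S$, $x_1,\dots,x_m=x$ and $z_r\in Q_r$ with $x_{r-1}=T_r(z_r)$ and $x_r=\Phi_{r,\zeta}(z_r)$. There are likewise points $x'_r,z'_r$ for $\zeta'$. The differences $w_r=x_r-x'_r$ satisfy $w_m=0$ and
\begin{equation}\label{eq:chain}
w_r=(1-\tau_r)w_{r-1}+\tau_r(z_r-z'_r)+\tau_r\big(\zeta_{i(r)}D_r(z_r)-\zeta'_{i(r)}D_r(z'_r)\big).
\end{equation}
We have no bound on $z_r-z'_r$, but $w_{r-1}\cdot(z_r-z'_r)\ge0$ because $T_r$ is monotone. Taking the scalar product of \eqref{eq:chain} with $w_{r-1}$ therefore gives $(1-\tau_r)|w_{r-1}|\le|w_r|+2R\tau_r$. Since $\prod_r(1-\tau_r)\ge\frac12$, backward induction yields $|w_r|\le36R\sigma$ for all $r$. Applying $P$ to \eqref{eq:chain} and using Lemma~\ref{lem:block},
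\[
\big|Pw_r-Pw_{r-1}-\tau_r(\zeta_{i(r)}-\zeta'_{i(r)})v_r\big|\le\tau_r(36R\sigma+3\delta).
\]
We sum over $r$ and use \eqref{eq:hull}. The vector $e=\xi(\zeta)-\xi(\zeta')-w_0$ then satisfies
\[
|Pe|\le9\sigma(36R\sigma+3\delta),\qquad|e|\le(36R+1)\sigma .
\]
As $\sigma\le\delta$, it belongs to $\cE$ for a suitable $C$.

Now fix $x$ in \eqref{eq:packing}. We may assume that $x\in S_{\zeta'}$ for some $\zeta'$, which we fix together with its chain, and we put $y=x'_0-\xi(\zeta')$. We have shown that $x\in S_\zeta$ implies $y+\xi(\zeta)=x_0+e\in S+\cE$. This proves the theorem.
\end{proof}

\section{Oscillatory integrals along solutions}\label{sec:avg}

Fix $q\in(1,2]$ and $\theta_0\in(0,1/q']$. A \emph{weight} is a positive function $g$ on $[0,1]$ with $\|g\|_{L^q}=1$. For an interval $I$ we write $G(I)=\|g\|_{L^q(I)}$. By H\"older's inequality, and because $q\le2$,
\begin{equation}\label{eq:G}
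\int_Ig\le|I|^{1/q'}G(I),\qquad\sum_kG(I_k)^2\le G(I)^2\quad\text{for non-overlapping }I_k\subset I .
\end{equation}
For a tensor-valued function $F(t,x)$ and a continuous path $Y$ on an interval $J$, set
\[
[F;Y]_{\theta,R,J}\coloneqq\sup_{I\subset J,\ |z|\le R}\ \frac1{|I|^\theta G(I)}\Big|\int_IF(t,Y_t+z)\dif t\Big| .
\]
We omit $J$ when it is $[0,1]$, and often abbreviate $\int_IF(t,Y_t)\dif t$ to $\int_IF(Y)$. Put $C_\theta=(1-2^{-\theta})^{-1}$ and $c_0=1/(4C_{\theta_0})$. Given a vector field $\beta$, we call $Y$ \emph{$\beta$-stable on $J$} if
\[
[\nabla\beta;Y]_{\theta_0,1,J}<c_0 .
\]
The next lemma collects two deterministic facts in the spirit of \cite{CG}. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:young}
Let $F$ and $\beta$ be $C^1$ in $x$ and bounded, together with their gradients, by multiples of $g(t)$. Let $Y,w,e$ be continuous paths on $J=[s,t]$.
\begin{enumerate}
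\item If $\sup_J|w|\le1$, then for $\theta>0$, $I\subset J$ and $R\ge0$,
\begin{gather}
\Big|\int_I\big(F(Y+w)-F(Y)\big)\Big|\le C_\theta[\nabla F;Y]_{\theta,1,J}\,|I|^\theta G(I)\,\|w\|_{V(J)},\label{eq:young1}\\
[F;Y+w]_{\theta,R,J}\le[F;Y]_{\theta,R,J}+C_\theta[\nabla F;Y]_{\theta,R+1,J}\,\|w\|_{V(J)} .\label{eq:young2}
\end{gather}
\item If $Y$ is $\beta$-stable on $J$, $\|e\|_{V(J)}\le\frac14$ and $w=e+\int_s^\cdot(\beta(Y+w)-\beta(Y))$, then
\begin{equation}\label{eq:stab}
\|w\|_{V(J)}\le2\|e\|_{V(J)},\qquad\|w-e\|_{V(J)}\le G(J)\|e\|_{V(J)} .
\end{equation}
The same holds if $\|w\|_{V(J)}<\infty$ and the integral is replaced by a pointwise limit of such integrals, along a sequence of fields for each of which $Y$ is stable.
\end{enumerate}
\end{lemma}

\begin{definition}
Let $\lambda,A\ge1$. A \emph{$(\lambda,A)$-datum} consists of a process $X$ satisfying Conditions~\ref{cond}, a weight $g$, and two deterministic measurable functions:
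\begin{itemize}
\item a vector field $\beta$, of class $C^2$ in $x$, with $|\nabla^m\beta(t,x)|\le\lambda^Ag(t)$ for $m=0,1,2$;
\item a real function $f$ with $|f(t,x)|\le g(t)$, such that each $f(t,\cdot)$ is smooth with Fourier transform supported in $\{\lambda/2\le|\omega|\le2\lambda\}$.
\end{itemize}
A \emph{solution on $J$} is a continuous path $Y$ with $Y_{s,t}=X_{s,t}+\int_s^t\beta(Y)$ for all $[s,t]\subset J$. A family of events, one for each datum, is \emph{negligible} if for all $A$ and $p$ their outer probabilities are at most $C_{A,p}\lambda^{-p}$, uniformly over $(\lambda,A)$-data.
\end{definition}

By Bernstein's inequality, each partial derivative of $f$ of order $m$ is $C_m\lambda^m$ times a function of the same kind as $f$. In proving that an event is negligible we may always assume that $\lambda$ is large.

\begin{theorem}[Averaging]\label{thm:avg}
Let $0\le\rho<1/(q'H)$ and $\theta=1/q'-H\rho$. Then the following holds.
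\begin{itemize}
\item[$(U_\rho)$] For every $\eps>0$, outside a negligible event, every $\beta$-stable solution $Y$ on any interval $J$ with $\sup_J|Y|\le2\lambda^A$ satisfies
\[
[\nabla^mf;Y]_{\theta,2,J}<\lambda^{m-\rho+\eps},\qquad m=0,1,2 .
\]
\end{itemize}
\end{theorem}

We shall pass back and forth between $(U_\rho)$ and a statement about a single integral:
\begin{itemize}
\item[$(P_\rho)$] Let $Y$ be the solution on $[0,1]$ with $Y_0=0$. The event that $Y$ is $\beta$-stable and $|\int_0^1f(Y)|>\lambda^{-\rho}$ is negligible.
\end{itemize}
In the next two lemmas $\rho$ and $\theta$ are as in the theorem. The first is a rescaling argument.

\begin{lemma}\label{lem:PU}
$(P_\rho)$ implies $(U_\rho)$.
\end{lemma}

\begin{proof}
Assume $\eps\le1$ and put $\eps'=\eps/(2+2\rho)$. We show that, outside a negligible event, all $Y$ and $J$ as in $(U_\rho)$ satisfy
\begin{equation}\label{eq:dyadic}
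\Big|\int_If(Y+z)\Big|\lesssim\lambda^{\eps/2-\rho}\ell^\theta G(I)
\end{equation}
for all $|z|\le2$ and all dyadic intervals $I=[s,s+\ell]\subset J$ with $\ell\le\frac12$. This is enough. Indeed, up to a null set any interval is a union of such intervals with at most two of each length, so $[f;Y]_{\theta,2,J}\lesssim\lambda^{\eps/2-\rho}$, and the same applies to the normalised derivatives of $f$.

Put $\widetilde\lambda=\lambda\ell^H$, and note that $\ell^{1/q'}=\widetilde\lambda^\rho\lambda^{-\rho}\ell^\theta$. If $\widetilde\lambda\le\lambda^{\eps'}$, then \eqref{eq:dyadic} follows from \eqref{eq:G}. So let $\widetilde\lambda>\lambda^{\eps'}$, and let $y,z'$ be points of the lattice $\lambda^{-A-\rho-2}\mathbb Z^d$ with $|y|\le3\lambda^A$ and $|z'|\le3$. The number of triples $(I,y,z')$ is polynomial in $\lambda$. For each of them take $\widetilde X$ from \eqref{eq:rescale} and define
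\begin{gather*}
\widetilde g(t)=\frac{\ell^{1/q}}{G(I)}\,g(s+\ell t),\qquad\widetilde f(t,x)=\frac{\ell^{1/q}}{G(I)}\,f(s+\ell t,y+z'+\ell^Hx),\\
\widetilde\beta(t,x)=\ell^{1-H}\beta(s+\ell t,y+\ell^Hx).
\end{gather*}
Since $|\nabla^m\widetilde\beta|\le\ell^{-H}\lambda^A\widetilde g\le\lambda^{A+1}\widetilde g$, this is a $(\widetilde\lambda,(A+1)/\eps')$-datum. Its solution from $0$ is $\widetilde Y_t=\ell^{-H}(Y^y_{s+\ell t}-y)$, where $Y^y$ is the solution on $I$ with $Y^y_s=y$. By $(P_\rho)$ and a union bound, outside a negligible event we have for all triples
\begin{equation}\label{eq:triples}
\widetilde Y\text{ is }\widetilde\beta\text{-stable}\quad\Longrightarrow\quad\Big|\int_If(Y^y+z')\Big|\le\ell^{1/q'}G(I)\widetilde\lambda^{-\rho}=\lambda^{-\rho}\ell^\theta G(I).
\end{equation}

Given $Y$, $I$ and $z$, let $y$ and $z'$ be lattice points nearest to $Y_s$ and $z$. By \eqref{eq:stab} with the constant path $e=y-Y_s$, we have $\sup_I|Y^y-Y|\lesssim\lambda^{-A-\rho-2}$. A change of variables, the bound on $\nabla^2\beta$ and \eqref{eq:G} then give
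\[
[\nabla\widetilde\beta;\widetilde Y]_{\theta_0,1}\le\ell^{\theta_0}[\nabla\beta;Y^y]_{\theta_0,1,I}\le2^{-\theta_0}(c_0+C\lambda^{-2})<c_0 .
\]
Hence \eqref{eq:triples} applies. Since $|\nabla f|\lesssim\lambda g$, replacing $Y^y+z'$ by $Y+z$ changes the integral by $O(\lambda^{-\rho}\ell^{1/q'}G(I))$. This proves \eqref{eq:dyadic}.
\end{proof}

The second lemma improves the exponent. We cut $[0,1]$ into $K$ pieces, bound the integral over each by $(U_\rho)$, and use Theorem~\ref{thm:CM} to obtain square-root cancellation between the pieces.

\begin{lemma}\label{lem:UP}
There is $\kappa\in(0,1)$, depending only on $H$, such that $(U_\rho)$ implies $(P_{\rho'})$ with $\rho'=\rho+\kappa\theta/2$.
\end{lemma}

\begin{proof}
Let $m_0=\lceil5/\eta\rceil$, $\kappa=1/(3m_0+4)$ and $\eps=\kappa\theta/8$. Let $K$ be the power of $2$ in $[\lambda^\kappa,2\lambda^\kappa)$, and put
\[
n=K^{m_0},\qquad M=\lambda^\eps,\qquad a=\lambda^{\eps-\rho},\qquad\Gamma=aM^2K^{-\theta}.
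\]
With these choices $M\le K$, $a/K\le\Gamma$ and
\begin{equation}\label{eq:gap}
\lambda^{-\rho'}\ge M\Gamma .
\end{equation}

\emph{Step 1: reduction to an independent perturbation.} Let $S$ be the set of continuous paths $x$ for which the solution of $Y=x+\int_0^\cdot\beta(Y)$ is $\beta$-stable on $[0,1]$ and satisfies
\begin{equation}\label{eq:S}
[\nabla^mf;Y]_{\theta,2}<\lambda^ma\quad(m=0,1,2),\qquad\Big|\int_0^1f(Y)\Big|>\lambda^{-\rho'} .
\end{equation}
For $x=X$ we have $\|Y\|_\infty\le\|X\|_\infty+\lambda^A\le2\lambda^A$ outside a negligible event. By $(U_\rho)$ it is thus enough to show that $\{X\in S\}$ is negligible. In the uniform topology $Y$ depends continuously on $x$, and by \eqref{eq:G} the quantities defining $S$ depend continuously on $Y$. So $S$ is open, and $\PP[X\in S]\le\liminf_N\PP[X^N\in S]$.

Fix $N\ge n$. We apply Theorem~\ref{thm:CM} to the law of $X^N$ on $\cP_N$. Let $P$ be the orthogonal projection whose kernel consists of the paths vanishing on the grid of mesh $1/n$. Its rank is $dn$. Let $\delta=n^{-\eta}$ and
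\[
\xi(\zeta)=\frac M\lambda\sum_{k=1}^K\zeta_k\Delta_k ,
\]
where the $\zeta_k$ are independent, with a fixed density in $C^\infty_c((0,1)^d)$. By Lemma~\ref{lem:grid} we may take $\sigma=CK^3/\lambda$. The hypothesis $\sigma\le c\delta(dn)^{-2}$ holds for large $\lambda$, since $K^{3m_0+3}=o(\lambda)$. For $e\in\cE$, the same lemma applied to $Pe$ and $e-Pe$ gives $\|e\|_V\lesssim n^{-\eta}\sigma\lesssim K^{-2}\lambda^{-1}$. Hence
\begin{equation}\label{eq:reduction}
\PP[X\in S]\le2\sup_y\PP[\mathcal B_y],
\end{equation}
where $y$ ranges over continuous paths and $\mathcal B_y$ is the event that
\[
y+\xi(\zeta)=x+e\quad\text{for some }x\in S\text{ and some }e\text{ with }\|e\|_V\le(K\lambda)^{-1}.
\]

\emph{Step 2: the pieces.} Fix $y$, and let $Z^\zeta$ solve $Z^\zeta=y+\xi(\zeta)+\int_0^\cdot\beta(Z^\zeta)$. Put
\[
I_k=\big[\tfrac{k-1}K,\tfrac kK\big],\qquad G_k=G(I_k),\qquad\Xi_k(\zeta)=\int_{I_k}f(Z^\zeta),
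\]
and $\gamma_k=G_{k-1}+G_k+1/K$ for $k\ge2$. By \eqref{eq:G}, $\sum_kG_k^2\le1$ and $\sum_kG_k\gamma_k\le3$. The function $\Xi_k$ is continuous, and depends only on $\zeta_1,\dots,\zeta_k$.

Fix $\zeta\in\mathcal B_y$, with its $x$ and $e$, and let $Y$ be the solution driven by $x$. By \eqref{eq:stab}, $\|Z^\zeta-Y\|_V\le2(K\lambda)^{-1}$. From \eqref{eq:young1} and \eqref{eq:S} we get
\begin{equation}\label{eq:large}
\Big|\sum_{k=1}^K\Xi_k(\zeta)\Big|\ge\lambda^{-\rho'}-Ca/K,\qquad|\Xi_1(\zeta)|\lesssim\Gamma .
\end{equation}
Let $k\ge2$, and let $\zeta'$ be any parameter with $\zeta'_j=\zeta_j$ for $j\le k-2$. Put $h=\xi(\zeta')-\xi(\zeta)$, $s=(k-2)/K$ and $J=I_{k-1}\cup I_k$. On $[0,s]$ we have $h=0$ and $Z^{\zeta'}=Z^\zeta$. For $t\in J$, therefore,
\[
Z^{\zeta'}_t-Y_t=h_t+(Z^\zeta_s-Y_s)+e_{s,t}+\int_s^t\big(\beta(Z^{\zeta'})-\beta(Y)\big).
\]
Here $\|h\|_{V(J)}\lesssim M/\lambda$, and the next two terms have norm $\lesssim(K\lambda)^{-1}$. The second bound in \eqref{eq:stab} yields
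\[
\|Z^{\zeta'}-Y-h\|_{V(J)}\lesssim\gamma_kM/\lambda .
\]
By \eqref{eq:young2} and \eqref{eq:S}, $[\nabla^mf;Y+h]_{\theta,1,J}\lesssim\lambda^maM$ for $m=0,1$. We use the case $m=0$ directly, and the case $m=1$ in \eqref{eq:young1} with base path $Y+h$, to obtain
\begin{equation}\label{eq:pieces}
\Big|\int_{I_k}f(Y+h)\Big|\lesssim\Gamma G_k,\qquad\Big|\Xi_k(\zeta')-\int_{I_k}f(Y+h)\Big|\lesssim\Gamma G_k\gamma_k .
\end{equation}

We now average over $\zeta'_{k-1}$ and $\zeta'_k$, keeping $\zeta$ and $Y$ fixed. For $t\in I_k$, the point $Y_t+h_t$ is a fixed vector plus $M/\lambda$ times a convex combination of $\zeta'_{k-1}$ and $\zeta'_k$. One of these thus has a coefficient of at least $M/(2\lambda)$. By its Fourier support, for every integer $p$ the function $f(t,\cdot)$ is the $p$-th iterated Laplacian of a function bounded by $C_p\lambda^{-2p}g(t)$. Integrating by parts against the density, we find that the average of $f(t,Y_t+h_t)$ is at most $C_pM^{-2p}g(t)$ in absolute value. Taking $p$ large in terms of $\rho$ and $\eps$, the average of $\int_{I_k}f(Y+h)$ is $O(\Gamma G_k/K)$.

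\emph{Step 3: cancellation.} Let $\cG_k=\sigma(\zeta_1,\dots,\zeta_k)$. For $k\ge2$ define the $\cG_{k-2}$-measurable event
\[
\Omega_k=\Big\{\sup_{\zeta_{k-1},\zeta_k}|\Xi_k|\le C\Gamma G_k,\quad\big|\E[\Xi_k\mid\cG_{k-2}]\big|\le C\Gamma G_k\gamma_k\Big\}.
\]
By \eqref{eq:pieces} and the preceding paragraph, $\mathcal B_y\subset\Omega_k$ for all $k\ge2$ if $C$ is large enough. Put
\[
N_k=1_{\Omega_k}\big(\Xi_k-\E[\Xi_k\mid\cG_{k-2}]\big).
\]
Then $|N_k|\le2C\Gamma G_k$, and the $N_k$ with $k$ of a given parity are martingale differences. On $\mathcal B_y$, \eqref{eq:large} and \eqref{eq:gap} give
\[
\Big|\sum_{k\ge2}N_k\Big|\ge\lambda^{-\rho'}-O(\Gamma)\ge\tfrac12M\Gamma .
\]
Since $\sum_kG_k^2\le1$, Azuma's inequality for each parity yields $\PP[\mathcal B_y]\le4e^{-cM^2}$, uniformly in $y$. As $M=\lambda^\eps$, the lemma follows from \eqref{eq:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
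$(P_0)$ holds because $\int_0^1g\le1$. Applying Lemmas~\ref{lem:PU} and~\ref{lem:UP} in turn multiplies $\theta=1/q'-H\rho$ by $1-H\kappa/2$. After finitely many rounds we pass any given $\rho<1/(q'H)$. So $(P_\rho)$ holds, and $(U_\rho)$ follows by Lemma~\ref{lem:PU}.
\end{proof}

The case $\beta=0$ shows that $X$ is as irregular as fBm in the sense of \cite{CG}.

\begin{corollary}[Irregularity and local times]
Let $X$ satisfy Conditions~\ref{cond} and let $0<\rho<1/(2H)$. There is $\gamma>\frac12$ such that almost surely
\[
\sup_{\omega\in\R^d}\ \sup_{0\le s<t\le1}\frac{(1+|\omega|)^\rho}{(t-s)^\gamma}\Big|\int_s^te^{i\omega\cdot X_r}\dif r\Big|<\infty .
\]
In particular, if $Hd<1$, the occupation measure of $X$ has a density in the $L^2$-Sobolev space of every order below $\frac1{2H}-\frac d2$.
\end{corollary}

\begin{proof}
Take $q=2$, $g=1$, $\beta=0$ and $\rho_1\in(\rho,\frac1{2H})$. Apply $(U_{\rho_1})$ with $\eps=\rho_1-\rho$ and $\lambda=2^j$ to $\cos(\omega\cdot x)$ and $\sin(\omega\cdot x)$, for $\omega$ in a $\lambda^{-\rho}$-net of the annulus of polynomial cardinality. By Borel--Cantelli the bound holds on all the nets, with $\gamma=1-H\rho_1$. It extends to all $\omega$ because $|e^{i\omega\cdot X_r}-e^{i\omega'\cdot X_r}|\le|\omega-\omega'|\,\|X\|_\infty$. The last claim follows from Plancherel's theorem.
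\end{proof}

\section{Equations with distributional drift}\label{sec:sde}

Let $C^\alpha=B^\alpha_{\infty,\infty}(\R^d;\R^d)$. Fix a smooth, real and even function $\chi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For $b\in L^q([0,1];C^\alpha)$, let $b^j$ be obtained from $b$ by the spatial Fourier multiplier $\chi(2^{-j}\,\cdot\,)$.

\begin{definition}
A \emph{solution} of \eqref{eq:sde} is a continuous path $Y$ such that $Y-X$ has finite $2$-variation and
\[
Y_t=y+X_t+\lim_{j\to\infty}\int_0^tb^j(r,Y_r)\dif r,\qquad t\in[0,1].
\]
\end{definition}

The definition concerns one trajectory of $X$ at a time, and involves no adaptedness. If $\alpha>0$, then $b^j\to b$ in $L^1([0,1];L^\infty)$, and the solutions are exactly those of the classical integral equation. We can now state our main result.

\begin{theorem}[Regularisation by log-concave noise]\label{thm:main}
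Let $X$ satisfy Conditions~\ref{cond}, and let
\[
q\in(1,2],\qquad\alpha>1-\frac1{q'H},\qquad b\in L^q([0,1];C^\alpha).
\]
On an event of probability one, \eqref{eq:sde} has exactly one solution for every $y\in\R^d$. This solution is a locally Lipschitz function of $y$ in the uniform norm, and it is the uniform limit of the solutions from $y$ with drifts $b^j$. In particular, it is adapted to the completed filtration of $X$.
\end{theorem}

\begin{proof}
We add the frequencies of $b$ one block at a time. Stability for the blocks already added allows Theorem~\ref{thm:avg} to control the next block, and this in turn preserves stability.

\emph{Step 1: the event.} We may assume $\alpha<1$. Choose $\rho\in(1-\alpha,1/(q'H))$, and put $\theta_0=\theta=1/q'-H\rho$ and $\eps=(\alpha+\rho-1)/2$. Let $g$ be the weight proportional to $1+\|b(t)\|_{C^\alpha}$. The block $f_j=b^{j+1}-b^j$ has frequencies in the annulus corresponding to $\lambda=2^{j+1}$, and $|f_j|\lesssim2^{-j\alpha}g$. With $a_0=3+|\alpha|$, we have $|\nabla^mb^j|\le2^{ja_0}g$ for $m\le2$ and $j$ large. Fix an integer $a_1\ge(a_0+1)/(H\rho)$, and let $A=a_1+2$.

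Apply $(U_\rho)$, with $\eps/2$ in place of $\eps$, to $\beta=b^j$ and to the normalised components of $f_j$. By Borel--Cantelli, almost surely the following holds for all large $j$: every $b^j$-stable solution $Y$ for the drift $b^j$, on any interval $J$ and with $\sup_J|Y|\le2^{jA}$, satisfies
\begin{equation}\label{eq:block}
[\nabla^mf_j;Y]_{\theta,2,J}\le2^{j(m-1-\eps)},\qquad m=0,1,2 .
\end{equation}
The rest of the proof is deterministic. Fix such a trajectory of $X$, and let $j_0$ be any sufficiently large integer. Put $\ell=2^{-j_0a_1}$. By \eqref{eq:G}, any continuous path $Y$ on an interval $J$ of length $\ell$ satisfies
\begin{equation}\label{eq:low}
[\nabla b^{j_0};Y]_{\theta,1,J}\le2^{j_0a_0}\ell^{H\rho}\le2^{-j_0},\qquad\int_J|b^{j_0}(Y)|\le2^{-j_0}.
\end{equation}

\emph{Step 2: short intervals.} Let $J=[s,s+\ell]$ and $|y|\le2^{j_0(a_1+1)}$. Let $Y^j$ be the solution on $J$ with drift $b^j$ and $Y^j_s=y$. We claim that for every $j\ge j_0$ the path $Y^j$ satisfies \eqref{eq:block}, and
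\begin{equation}\label{eq:step}
\|Y^{j+1}-Y^j\|_{V(J)}\le4\cdot2^{-j(1+\eps)} .
\end{equation}
Suppose this is known for all $i$ with $j_0\le i<j$. For these $i$ we have $\|Y^j-Y^i\|_{V(J)}\le8\cdot2^{-i(1+\eps)}$, so \eqref{eq:young2} and \eqref{eq:block} give
\[
[\nabla f_i;Y^j]_{\theta,1,J}\le2^{-i\eps}+8C_\theta\,2^{i(1-\eps)}2^{-i(1+\eps)}\lesssim2^{-i\eps}.
\]
Summing over $i$ and using \eqref{eq:low},
\begin{equation}\label{eq:stable}
[\nabla b^j;Y^j]_{\theta,1,J}\le2^{-j_0}+C2^{-j_0\eps}<c_0/2 .
\end{equation}
Also $\sup_J|Y^j|\le|y|+2\|X\|_\infty+1\le2^{j_0A}$. Hence $Y^j$ satisfies \eqref{eq:block}, and by the case $m=1$ it is $b^{j+1}$-stable too. The difference $w=Y^{j+1}-Y^j$ solves
\[
w=e+\int_s^\cdot\big(b^{j+1}(Y^j+w)-b^{j+1}(Y^j)\big),\qquad e=\int_s^\cdot f_j(Y^j).
\]
By the case $m=0$ and \eqref{eq:G}, $\|e\|_{V(J)}\le2\cdot2^{-j(1+\eps)}$. Now \eqref{eq:stab} gives \eqref{eq:step}, which proves the claim.

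Consequently there is a path $Y$ with $\|Y-Y^i\|_{V(J)}\le8\cdot2^{-i(1+\eps)}$ for all $i\ge j_0$. The computation leading to \eqref{eq:stable} shows that $Y$ is $b^j$-stable on $J$ for every $j\ge j_0$. By \eqref{eq:young1} and \eqref{eq:G}, the path $\int_s^\cdot(b^j(Y^j)-b^j(Y))$ tends to $0$ in $V(J)$. Since $\int_s^\cdot b^j(Y^j)=Y^j-y-X_{s,\cdot}$, we conclude that
\begin{equation}\label{eq:conv}
\int_s^\cdot b^j(Y)\longrightarrow Y-y-X_{s,\cdot}\quad\text{in }V(J).
\end{equation}
By \eqref{eq:low} and \eqref{eq:step}, the limit is bounded by $1$.

\emph{Step 3: the whole interval.} Let $|y|\le2^{j_0}$, and apply Step 2 successively on the $1/\ell$ intervals of length $\ell$ that make up $[0,1]$. This is allowed, because every starting point is bounded by $2^{j_0}+\|X\|_\infty+1/\ell\le2^{j_0(a_1+1)}$. We obtain a solution $Y$ of \eqref{eq:sde}, which is $b^j$-stable on each of these intervals for all $j\ge j_0$.

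Let $Y'$ be any solution, with initial condition $y'$. On each of our intervals $J=[s,s+\ell]$, the difference $w=Y'-Y$ has finite $2$-variation and satisfies $w=w_s+\lim_j\int_s^\cdot(b^j(Y+w)-b^j(Y))$. By the last assertion of Lemma~\ref{lem:young}, $\sup_J|w|\le2|w_s|$ whenever $|w_s|\le\frac14$. Hence
\[
\|Y'-Y\|_\infty\le2^{1/\ell}|y'-y|\qquad\text{if }|y'-y|\le2^{-1/\ell-2}.
\]
This proves uniqueness and the local Lipschitz property. Finally, let $Z^j$ be the solution on $[0,1]$ from $y$ with drift $b^j$. On $J$, the difference $w=Z^j-Y$ solves $w=w_s+e^j+\int_s^\cdot(b^j(Y+w)-b^j(Y))$, where $\|e^j\|_{V(J)}\to0$ by \eqref{eq:conv}. Applying \eqref{eq:stab} on each interval in turn gives $Z^j\to Y$ uniformly. Since $j_0$ can be taken arbitrarily large, all initial conditions are covered.
\end{proof}

\begin{corollary}[The autonomous case]
Under Conditions~\ref{cond}, the conclusions of Theorem~\ref{thm:main} hold for every time-independent $b\in C^\alpha$ with $\alpha>1-\frac1{2H}$. If $H\le\frac12$, this includes every bounded H\"older continuous vector field.
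\end{corollary}

\begin{remark}[Sharpness]
The exponent $1-1/(q'H)$ is critical for the scaling \eqref{eq:rescale}. When it is positive, it cannot be lowered for any process in our class. Indeed, for $0<\alpha<1-1/(q'H)$, a drift in $L^q_tC^\alpha_x$ with two solutions is constructed in \cite[\S1.3]{GG}, assuming only that the noise is $\gamma$-H\"older for all $\gamma<H$. For Brownian motion and $q=2$ the exponent is $0$, and pathwise uniqueness can fail for drifts in $L^\infty_tC^\alpha_x$ with any $\alpha<0$ \cite{HR}.
\end{remark}

\appendix
\section{Young estimates}\label{app}

The arguments in this appendix are the usual ones of nonlinear Young integration \cite{CG}, adapted to our weighted seminorms.

\begin{proof}[Proof of Lemma~\ref{lem:young}]
Let $\Theta=[\nabla F;Y]_{\theta,1,J}$. For $I'\subset J$ and $z,z'$ in the unit ball, integrating the gradient along the segment from $z'$ to $z$ gives
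\[
\Big|\int_{I'}\big(F(Y+z)-F(Y+z')\big)\Big|\le\Theta\,|I'|^\theta G(I')\,|z-z'| .
\]
Divide $I$ into $2^j$ equal parts, let $w^j$ be equal on each part to the value of $w$ at its left endpoint, and put $\Sigma_j=\int_I(F(Y+w^j)-F(Y))$. Then $|\Sigma_0|\le\Theta|I|^\theta G(I)\sup_I|w|$. The paths $w^{j+1}$ and $w^j$ differ only on the right half of each part, by the increment of $w$ over the left half. By Cauchy--Schwarz and \eqref{eq:G},
\[
|\Sigma_{j+1}-\Sigma_j|\le\Theta\,2^{-(j+1)\theta}|I|^\theta G(I)\,\|w\|_{2\text{-var},I} .
\]
By dominated convergence $\Sigma_j\to\int_I(F(Y+w)-F(Y))$, so summing over $j$ proves \eqref{eq:young1}. Applying it with base path $Y+z$, for $|z|\le R$, proves \eqref{eq:young2}.

For the second part, $w-e$ is absolutely continuous, so $\|w\|_{V(J)}<\infty$. Let $J'=[s,u]\subset J$ be an interval on which $|w|\le1$. By \eqref{eq:young1} and the choice of $c_0$, the increment of $w-e$ over any $I\subset J'$ is at most $\frac14G(I)\|w\|_{V(J')}$. This bound is preserved by pointwise limits, so what follows also covers the last assertion of the lemma. By \eqref{eq:G},
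\[
\|w-e\|_{V(J')}\le\tfrac12G(J)\|w\|_{V(J')}\le\tfrac12\|w\|_{V(J')} .
\]
Hence $\|w\|_{V(J')}\le2\|e\|_{V(J)}\le\frac12$. As $w$ is continuous and $|w_s|\le\frac14$, the function $|w|$ never reaches $1$. We may therefore take $J'=J$, and both bounds in \eqref{eq:stab} follow.
\end{proof}

\begin{thebibliography}{AGSS26}

\bibitem[AGS08]{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.

\bibitem[AGSS26]{AGSS} L.~Ambrosio, L.~Gennaioli, G.~Savar\'e and A.~Shaposhnikov. Closability of Dirichlet forms and Rademacher's theorem for log-concave measures in Banach spaces. arXiv:2612.16454, 2026.

\bibitem[BF25]{BF} C.~Bellingeri and E.~Ferrucci. Wick integrals. arXiv preprint, December 2025; version of July 2026.

\bibitem[BG11]{BG} J.~Bourgain and L.~Guth. Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geom. Funct. Anal.}, 21:1239--1295, 2011.

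\bibitem[BK26]{BK} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem[BKL26]{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem[CG16]{CG} R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.}, 126:2323--2366, 2016.

\bibitem[CM44]{CM} R.~H. Cameron and W.~T. Martin. Transformations of Wiener integrals under translations. \emph{Ann. of Math.}, 45:386--396, 1944.

\bibitem[Dav07]{Dav} A.~M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, Art. rnm124, 2007.

\bibitem[GG22]{GG} L.~Galeati and M.~Gerencs\'er. Solution theory of fractional SDEs in complete subcritical regimes. arXiv:2207.03475, 2022.

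\bibitem[HL20]{HL} F.~A. Harang and C.~Ling. Regularity of local times associated to Volterra--L\'evy processes and path-wise regularization of stochastic differential equations. arXiv:2007.01093, 2020.

\bibitem[HR26]{HR} E.~Hess-Childs and K.~Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883, 2026.

\bibitem[L\^e20]{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.}, 25, paper 38, 2020.

\bibitem[McC97]{McC} R.~J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128:153--179, 1997.

\bibitem[NO02]{NO} D.~Nualart and Y.~Ouknine. Regularization of differential equations by fractional noise. \emph{Stochastic Process. Appl.}, 102:103--116, 2002.

\bibitem[Pey18]{Pey} R.~Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.}, 24:1489--1501, 2018.

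\bibitem[RT22]{RT} M.~Romito and L.~Tolomeo. Yet another notion of irregularity through small ball estimates. arXiv:2207.02716, 2022.

\bibitem[Ver80]{Ver} A.~Yu. Veretennikov. Strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Mat. Sb.}, 111:434--452, 1980.

\bibitem[Zvo74]{Zvo} A.~K. Zvonkin. A transformation of the phase space of a diffusion process that will remove the drift. \emph{Mat. Sb.}, 93:129--149, 1974.

\end{thebibliography}

\end{document}
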